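\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\renewcommand{\u}{\mathbf u}
\renewcommand{\S}{\mathbb S}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}
\allowdisplaybreaks

\begin{document}

\title[Global regularity in thin pipes]{Global regularity for the full Navier--Stokes--Fourier system in thin pipes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional Navier--Stokes--Fourier system of a perfect gas with constant transport coefficients has a global smooth solution for initial data of any size, provided the gas fills a sufficiently thin rectangular pipe with slip walls. The admissible thickness depends on pointwise bounds for the data and on none of their derivatives. The data need not be close to an equilibrium or to a one-dimensional flow. As the thickness tends to zero, the velocity and the temperature converge, uniformly up to $t=\infty$, to the solution of the one-dimensional system determined by the averages of mass, momentum and energy. The density converges strongly if and only if it does so initially.
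\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$, the velocity $\u$ and the temperature $\theta$ of a viscous heat conducting gas obey the balance laws
\begin{align}
\partial_t\rho+\div(\rho\u)&=0,\label{mass}\\
\partial_t(\rho\u)+\div(\rho\u\otimes\u)+\nabla p&=\div\S,\label{mom}\\
\partial_t(\rho E)+\div\big((\rho E+p)\u\big)&=\kappa\Delta\theta+\div(\S\u).\label{en}
\end{align}
Here $p$ is the pressure, $E$ the specific total energy, $\S$ the viscous stress and $\kappa$ the heat conductivity. We study this system in the pipes
\[
\Omega_\ep=\ep Q\times(0,1),\qquad Q=(0,a_1)\times(0,a_2),\qquad 0<\ep\le1,
\]
and write $x=(x_h,y)$ with $x_h\in\R^2$. For small $\ep$ one would like to replace it by the one-dimensional system
\begin{align}
\partial_t\tilde\rho+\partial_y(\tilde\rho\tilde u)&=0,\label{mass1}\\
\partial_t(\tilde\rho\tilde u)+\partial_y(\tilde\rho\tilde u^2+\tilde p)&=\nu\,\partial_y^2\tilde u,\label{mom1}\\
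\partial_t(\tilde\rho\tilde E)+\partial_y\big((\tilde\rho\tilde E+\tilde p)\tilde u\big)&=\kappa\,\partial_y^2\tilde\theta+\nu\,\partial_y(\tilde u\,\partial_y\tilde u),\label{en1}
\end{align}
which is globally well posed for large data \cite{KS}. This raises two questions. Does the three-dimensional flow inherit the global regularity of its model? Does it follow the model when the data are not already one-dimensional? We answer both affirmatively for the perfect gas with constant coefficients.

For incompressible fluids, global regularity in thin domains goes back to Raugel and Sell \cite{RS}; see also \cite{TZ,IRS}. For compressible fluids, the dimension reduction has mostly been studied for weak solutions. The barotropic case was treated by Vod\'ak \cite{Vo} and by Bella, Feireisl and Novotn\'y \cite{BFN}. The heat conducting case is due to B\v rezina, Kreml and M\'acha \cite{BrKM}, whose paper is our starting point. They assume that a classical one-dimensional solution exists on $[0,T]$, take data whose relative energy with respect to it tends to zero, and prove that weak solutions converge on $[0,T]$.

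The closest regularity result that we know of is that of Bella, Feireisl, Jin and Novotn\'y \cite{BFJN}. It gives strong solutions of the barotropic system on a finite time interval, for data whose $W^{1,4}\times W^{2,2}$ distance from a one-dimensional flow is exponentially small in a negative power of $\ep$. The global results \cite{MN,Ho97,HL18} for the full system require closeness to an equilibrium, at least in energy. In the present paper the time interval is infinite, and all three unknowns may vary by an arbitrarily large amount within each cross-section.

The proof rests on a scale-invariant H\"older estimate for $\u$ and $\theta$ which needs only upper and lower bounds on the density. It shows that a large value of $\u$ or $\theta$ carries a definite amount of energy, more than a thin pipe can hold. It also makes $\u$ and $\theta$ nearly constant on cross-sections. The density is not nearly constant there, but along each particle path it satisfies a small perturbation of the one-dimensional equation of Kazhikhov and Shelukhin.

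Section 2 lists the hypotheses, Section 3 describes the classes of solutions, and Section 4 states the results. Section 5 contains the H\"older estimate and two auxiliary proofs. Global existence is proved in Section 6. The limits $t\to\infty$ and $\ep\to0$ are treated in Section 7.

\section{Setting of the problem}

\subsection{Structural hypotheses for the 3D problem}

We assume
\[
p=R\rho\theta,\qquad E=\tfrac12|\u|^2+c_v\theta,\qquad
\S=\mu\big(\nabla\u+\nabla^T\u-\tfrac23\div\u\,\mathbb I\big)+\eta\div\u\,\mathbb I,
\]
with arbitrary constants $R,c_v,\mu,\kappa>0$ and $\eta\ge0$, and we put $\nu=\frac43\mu+\eta$. The walls are impermeable, frictionless and insulated:
\begin{equation}\label{bc}
\u\cdot\mathbf n=0,\qquad(\S\mathbf n)\times\mathbf n=0,\qquad\nabla\theta\cdot\mathbf n=0\qquad\text{on }\partial\Omega_\ep .
\end{equation}
The initial data are denoted by $(\rho_0,\u_0,\theta_0)$. With $\dot f=\partial_tf+\u\cdot\nabla f$, smooth solutions satisfy
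\begin{equation}\label{temp}
c_v\rho\dot\theta-\kappa\Delta\theta=\S:\nabla\u-p\div\u .
\end{equation}
We have $\S:\nabla\u\ge0$ and $\div\S=\div(\mathbb A\nabla\u)$, where $\mathbb A\xi=\mu\xi+(\frac\mu3+\eta)(\operatorname{tr}\xi)\mathbb I$. The tensor $\mathbb A$ is symmetric and $\mathbb A\xi:\xi\ge\mu|\xi|^2$. The equations are invariant under the scaling
\begin{equation}\label{scal}
(\rho,\u,\theta)(t,x)\mapsto(\rho,\,r\u,\,r^2\theta)(t_0+r^2t,\,x_0+rx),\qquad r>0.
\end{equation}

\subsection{Structural hypotheses for the 1D problem}

In \eqref{mass1}--\eqref{en1} we take $\tilde p=R\tilde\rho\tilde\theta$ and $\tilde E=\frac12\tilde u^2+c_v\tilde\theta$, with the boundary conditions $\tilde u=\partial_y\tilde\theta=0$ at $y=0,1$. The initial data $(\tilde\rho_0,\tilde u_0,\tilde\theta_0)$ may be discontinuous.

\section{Concepts of solutions}

\subsection{Smooth solutions to the 3D system}

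Reflect across the faces of $\Omega_\ep$, extending $\rho$ and $\theta$ evenly, and $u^i$ oddly in $x_i$ and evenly in the other variables. This gives functions on the torus
\[
\mathbb T_\ep=\R^3/(2\ep a_1\mathbb Z\times2\ep a_2\mathbb Z\times2\mathbb Z),
\]
which we also regard as periodic functions on $\R^3$. We call data and solutions \emph{smooth} if these extensions are $C^\infty$ and $\rho,\theta>0$. This encodes \eqref{bc} and the compatibility conditions. We write $\av f$ for the mean of $f$ over $\mathbb T_\ep$, and $Pf$ for its mean in $x_h$, which is a function of $y$. By symmetry, $\av{\rho\u}=0$ and $Pu^1=Pu^2=0$.

By the classical local theory \cite{Na,MN}, smooth data generate a unique smooth solution on a maximal interval $[0,T_{\max})$. Uniqueness preserves the symmetries. If $T_{\max}<\infty$, then $\|(\rho,\u,\theta)\|_{H^k}+\|(1/\rho,1/\theta)\|_\infty$ is unbounded for some $k$.

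\begin{proposition}\label{cont}
If $T_{\max}<\infty$, then $\rho+1/\rho+|\u|+\theta$ is unbounded on $[0,T_{\max})\times\mathbb T_\ep$.
\end{proposition}

Criteria of this kind, and stronger ones, are known \cite{SWZ,HL13,FWZ}. In Section 5.2 we give the argument in our setting, following those papers and Hoff \cite{Ho95}.

\subsection{Weak solutions to the 1D system}

A \emph{bounded weak solution} on $(0,T)\times(0,1)$, $T\le\infty$, is a triple with the following properties:
\begin{itemize}
\item $\tilde\rho>0$, $\tilde\theta\ge0$, and $\tilde\rho,1/\tilde\rho,\tilde u,\tilde\theta$ are bounded;
\item $\partial_y\tilde u,\partial_y\tilde\theta\in L^2((0,T)\times(0,1))$, and $\tilde u=0$ at $y=0,1$;
\item \eqref{mass1}--\eqref{en1} hold as integral identities that include the initial values of $\tilde\rho$, $\tilde\rho\tilde u$ and $\tilde\rho\tilde E$. Only the test functions for \eqref{mom1} are required to vanish at $y=0,1$.
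\end{itemize}
Classical solutions on $[0,T]$ belong to this class.

\begin{proposition}\label{uniq}
A bounded weak solution is determined by its initial data.
\end{proposition}

The theory of such solutions is due to Amosov and Zlotnik \cite{AZ,ZA}. A short proof of Proposition \ref{uniq} is included in Section 5.3. Existence will follow from the limit $\ep\to0$.

\section{Main results}

Mass and energy are conserved, so the expected equilibrium is given by
\[
\rho_*=\av{\rho_0},\qquad\theta_*=\frac{\av{\rho_0E_0}}{c_v\rho_*}.
\]

\begin{theorem}[Global regularity]\label{T1}
For every $M\ge1$ there are $\delta,c,C>0$, depending only on $M$, $Q$ and $R,c_v,\mu,\eta,\kappa$, with the following property. Let the smooth data on $\Omega_\ep$ satisfy
\begin{equation}\label{H1}
M^{-1}\le\rho_0\le M,\qquad\fint_{\Omega_\ep}\big(|\u_0|^2+\theta_0+|\log\theta_0|\big)\,dx\le M,
\end{equation}
\begin{equation}\label{H2}
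\ep^2N\le\delta,\qquad\text{where }N=1+\|\u_0\|_\infty+\|\theta_0\|_\infty^{1/2}.
\end{equation}
Then \eqref{mass}--\eqref{en}, \eqref{bc} has a unique smooth solution on $[0,\infty)\times\Omega_\ep$. For all $t>0$,
\begin{equation}\label{bounds}
C^{-1}\le\rho\le C,\qquad
\|\u(t)\|_\infty+\|\theta(t)\|_\infty^{1/2}\le C\min\big\{N,\ 1+t^{-1/4}+\ep t^{-3/4}\big\},
\end{equation}
and for $t\ge1$,
\begin{equation}\label{decay}
\|\rho(t)-\rho_*\|_\infty+\|\u(t)\|_\infty+\|\theta(t)-\theta_*\|_\infty\le Ce^{-ct}.
\end{equation}
\end{theorem}

In particular, for each $M$ there is $\ep_0(M)>0$ such that, when $\ep\le\ep_0(M)$, \emph{all} smooth data with
\begin{equation}\label{H3}
M^{-1}\le\rho_0\le M,\qquad M^{-1}\le\theta_0\le M,\qquad|\u_0|\le M
\end{equation}
generate global smooth solutions.

\begin{theorem}[Dimension reduction]\label{T2}
Let the smooth data $(\rho_{0,\ep},\u_{0,\ep},\theta_{0,\ep})$ satisfy \eqref{H3} with a fixed $M$. Suppose that, as $\ep\to0$,
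\begin{equation}\label{H4}
P\rho_{0,\ep}\to\tilde\rho_0,\qquad P(\rho_{0,\ep}u^3_{0,\ep})\to\tilde\rho_0\tilde u_0,\qquad
P(\rho_{0,\ep}E_{0,\ep})\to\tilde\rho_0\tilde E_0
\end{equation}
weakly-$*$ in $L^\infty(0,1)$. Then \eqref{mass1}--\eqref{en1} has a unique global bounded weak solution with these data, and the solutions given by Theorem \ref{T1} satisfy the following.
\begin{enumerate}
\item[(i)] For every $t_0>0$,
\[
\sup_{[t_0,\infty)\times\Omega_\ep}\big(|\u_\ep-(0,0,\tilde u)|+|\theta_\ep-\tilde\theta|\big)\to0 .
\]
\item[(ii)] $P\rho_\ep(t)\to\tilde\rho(t)$ weakly-$*$ in $L^\infty(0,1)$, uniformly in $t\ge0$.
\item[(iii)] With $d_\ep(t)=\fint_{\Omega_\ep}|\rho_\ep(t)-\tilde\rho(t)|^2dx$ we have, uniformly in $t\ge0$,
\[
c\,e^{-Ct}d_\ep(0)-o(1)\le d_\ep(t)\le Ce^{-ct}d_\ep(0)+o(1).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{H2} allows velocities of order $\ep^{-2}$ and temperatures of order $\ep^{-4}$. This is the scale-critical size. Indeed, the total energy is of order $\ep^2$, and the product of the total energy and $\|E_0\|_\infty^{1/2}$ is invariant under \eqref{scal}. The total energy is small only because the volume is: for $\ep=1/n$ our solutions also live on the fixed torus $\mathbb T_1$, where their energy and their distance from equilibrium are arbitrarily large.
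\end{remark}

\begin{remark}
Every family satisfying \eqref{H3} has a subsequence satisfying \eqref{H4}, so Theorem \ref{T2} describes all possible limits. In \cite{BrKM} the averages of the entropy must also converge to the entropy of the limit data, which makes the initial relative energy vanish. Without this condition two new effects appear.

First, the kinetic energy of the fluctuations turns into heat in an initial layer. For $\rho_0=\theta_0=1$ and $\u_0=(\sin\frac{\pi x_1}{\ep a_1},0,0)$ one finds $\tilde\theta_0=1+\frac1{4c_v}$. Second, by (iii), density fluctuations survive for times of order one. The limit system is still closed because $p$ is linear in $\rho$.
\end{remark}

\begin{remark}
The geometry and the boundary conditions are those of \cite{BrKM}, but the constitutive relations are different. We do not treat the temperature-dependent coefficients and the radiation pressure used there, and we do not treat curved cross-sections.
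\end{remark}

\section{Preliminary calculations}

\subsection{A H\"older estimate with rough density}

Let $\mathcal C_s=(-s^2,0]\times B_s$, and let $(z)_s$ be the mean of $z$ over $\mathcal C_s$. In the next lemma $A$ is either $\mathbb A$ or a positive scalar. The proof uses Campanato's iteration and a compactness argument in the manner of \cite{Gi,AL}. The point is that on small scales the continuity equation freezes $\rho$ in time, although $\rho$ stays rough in space.

\begin{lemma}\label{lin}
Let $\rho,\mathbf b,z,F$ be smooth on $\overline{\mathcal C_1}$, with $K^{-1}\le\rho\le K$, $|\mathbf b|\le2$ and
\[
\partial_t\rho+\div(\rho\mathbf b)=0,\qquad\rho(\partial_tz+\mathbf b\cdot\nabla z)-\div(A\nabla z)=\div F .
\]
Suppose that $|z|\le h$, and that $\fint_{\mathcal C_s}|F|^2\le h^2/s$ for $0<s\le s_0$, where $s_0\le1$. Then, with $C=C(K,A,s_0)$,
\[
\fint_{\mathcal C_s}|z-(z)_s|^2\le Ch^2s\quad(s\le1),\qquad
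\fint_{\mathcal C_s}|\nabla z|^2\le\frac{Ch^2}s\quad(s\le s_0/2).
\]
\end{lemma}

\begin{proof}
Test the equation by $\zeta^2(z-(z)_s)$ with a cut-off $\zeta$, and use the continuity equation. This gives
\begin{equation}\label{cacc}
\fint_{\mathcal C_{3s/4}}|\nabla z|^2\le C\fint_{\mathcal C_s}\big(s^{-2}|z-(z)_s|^2+|F|^2\big),\qquad s\le1 .
\end{equation}
So it is enough to prove the first estimate. Put $\phi(s)^2=\fint_{\mathcal C_s}|z-(z)_s|^2$.

\step1 Let $v\in L^2H^1(\mathcal C_{3/4})$ solve
\begin{equation}\label{frozen}
\varrho(x)\,\partial_tv=\div(A\nabla v),
\end{equation}
where $\varrho$ is measurable and $K^{-1}\le\varrho\le K$. Time mollifications of $v$ and their time derivatives solve the same equation. Testing by $\zeta^2v$ bounds $v$ in $L^\infty L^2$ and $\nabla v$ in $L^2L^2$ on a smaller cylinder. Since $A$ is symmetric, testing by $\zeta^2\partial_tv$ then bounds $\partial_tv$ in $L^2L^2$. Repeating this, we bound $v$, $\partial_tv$ and $\partial_t^2v$ in $L^\infty L^2$.

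Now apply the interior estimates for the constant coefficient operator $\div(A\nabla\cdot)$ at each fixed time. They bound $\partial_tv$ in $H^2\subset L^\infty$, and then $v$ in $W^{2,6}\subset C^1$. Hence
\[
\sup_{\mathcal C_{1/2}}\big(|\partial_tv|+|\nabla v|\big)\le C(K,A)\|v\|_{L^2(\mathcal C_{3/4})}.
\]
We can therefore fix $\lambda=\lambda(K,A)\in(0,\frac12)$ such that $\fint_{\mathcal C_\lambda}|v-(v)_\lambda|^2\le\lambda/2$ whenever $\int_{\mathcal C_{3/4}}|v|^2\le|\mathcal C_1|$.

\step2 We claim that there is $\gamma=\gamma(K,A)\in(0,1)$ such that, for any solution of the two equations with $K^{-1}\le\rho\le K$,
\begin{equation}\label{onestep}
|\mathbf b|\le\gamma,\quad\fint_{\mathcal C_1}|z|^2\le1,\quad\fint_{\mathcal C_1}|F|^2\le\gamma^2
\qquad\Longrightarrow\qquad\phi(\lambda)^2\le\lambda .
\end{equation}
Otherwise take counterexamples with $\gamma_n\to0$. By \eqref{cacc}, along a subsequence $z_n\rightharpoonup v$ in $L^2H^1(\mathcal C_{3/4})$ and $\rho_n\to\varrho$ weakly-$*$. Since $\mathbf b_n\to0$, we have $\partial_t\varrho=0$.

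The functions $\rho_n$ and $\rho_nz_n$ are bounded in $L^2$, and their time derivatives are bounded in $L^2H^{-1}$. By the Aubin--Lions lemma both sequences are precompact in $L^2H^{-1}(\mathcal C_{3/4})$. Pairing them with $z_n$, we obtain first $\rho_nz_n\rightharpoonup\varrho v$, and then $\int\zeta\rho_n|z_n|^2\to\int\zeta\varrho|v|^2$ for $\zeta\in C_c^\infty(B_{3/4})$. It follows that $\int\zeta\rho_n|z_n-v|^2\to0$, so $z_n\to v$ in $L^2(\mathcal C_{1/2})$. As $v$ solves \eqref{frozen}, this contradicts Step 1.

\step3 Let $s_1=\min\{s_0,\gamma/2\}$ and $\Lambda=h\max\{\gamma^{-1},s_1^{-1/2}\}$, so that $\phi(s_1)\le\Lambda s_1^{1/2}$. Suppose $s\le s_1$ and $\phi(s)\le\Lambda s^{1/2}$. Rescale $(z-(z)_s)/(\Lambda s^{1/2})$ from $\mathcal C_s$ to $\mathcal C_1$. The new drift is $s\mathbf b$ and the new source is $s^{1/2}F/\Lambda$, so \eqref{onestep} applies and gives $\phi(\lambda s)\le\Lambda(\lambda s)^{1/2}$. Induction completes the proof.
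\end{proof}

\begin{proposition}\label{hold}
Let a smooth solution on $[t_0-2r^2,t_0]\times\R^3$ satisfy $K^{-1}\le\rho\le K$ and $E\le h^2$, where $rh\le1$. Then each $f\in\{h\u,E,\theta\}$ satisfies
\[
|f(t,x)-f(t',x')|\le C(K)\,h^2\left(\frac{|x-x'|+|t-t'|^{1/2}}r\right)^{1/2}
\]
for all $t,t'\in[t_0-r^2,t_0]$ and $x,x'\in\R^3$.
\end{proposition}

\begin{proof}
By \eqref{scal} we may assume $r=1$ and $h\le1$. Centre the cylinders at any point of $[t_0-1,t_0]\times\R^3$. Lemma \ref{lin} applies to $z=\mathbf b=\u$ with $F=-p\mathbb I$ and $s_0=1$, since $|\u|+|F|\le Ch$. In particular $\fint_{\mathcal C_s}|\nabla\u|^2\le Ch^2/s$ for $s\le\frac12$. Next, \eqref{en} can be written as
\[
\rho\dot E-\frac\kappa{c_v}\Delta E=\div F,\qquad F=\S\u-p\u-\frac\kappa{2c_v}\nabla|\u|^2 .
\]
Here $|F|\le Ch(|\nabla\u|+h^2)$, so $\fint_{\mathcal C_s}|F|^2\le Ch^4/s$ for $s\le\frac12$. Thus the lemma applies to $z=E$, with $Ch^2$ in place of $h$. The mean oscillation bounds hold at every centre, and Campanato's telescoping argument turns them into the stated bounds for $\u$ and $E$. The bound for $\theta$ follows from these two.
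\end{proof}

\subsection{Proof of Proposition \ref{cont}}

Suppose that $T_{\max}<\infty$ and that $\rho,1/\rho,\u,\theta$ are bounded. In this subsection constants may depend on the solution and on $\ep$, but not on $t<T_{\max}$. Testing \eqref{mom} by $\u$ and \eqref{temp} by $\theta$ gives $\nabla\u,\nabla\theta\in L^2L^2$.

Let $G=\nu\div\u-p$ and $\omega=\operatorname{curl}\u$. From $\rho\dot\u=\nabla G-\mu\operatorname{curl}\omega$ we get
\[
\|\nabla G\|_q+\|\nabla\omega\|_q\le C\|\dot\u\|_q\quad(q=2,6),\qquad\|\nabla\u\|_6\le C(1+\|\dot\u\|_2).
\]
Testing the same equation by $\partial_t\u$ yields
\[
\frac12\frac d{dt}\int\Big(\frac{G^2}\nu+\mu|\omega|^2\Big)+\int\rho|\dot\u|^2=\int\rho\dot\u\cdot(\u\cdot\nabla\u)-\frac1\nu\int G\,\partial_tp .
\]
Since $p=\frac R{c_v}(\rho E-\frac12\rho|\u|^2)$, equation \eqref{en} gives $\partial_tp=\div J-\frac R{c_v}\rho\u\cdot\dot\u$ with $|J|\le C(1+|\nabla\u|+|\nabla\theta|)$. Hence $\nabla\u\in L^\infty L^2$ and $\dot\u\in L^2L^2$.

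Applying $\partial_t+\div(\u\,\cdot)$ to the momentum equation, we find $\rho\ddot\u-\div(\mathbb A\nabla\dot\u)=\div F$ with $|F|\le C(1+|\nabla\u|^2+|\dot\theta|)$. Test this by $\dot\u$, and add \eqref{temp} tested by $L\partial_t\theta$ with $L$ large. For $Y=1+\int(\rho|\dot\u|^2+L\kappa|\nabla\theta|^2)$ we obtain
\[
Y'+c\big(\|\nabla\dot\u\|_2^2+\|\dot\theta\|_2^2\big)\le CY+C\|\nabla\u\|_2\|\nabla\u\|_6^3\le C(1+\|\dot\u\|_2)Y .
\]
So $\nabla\u\in L^\infty L^6$, and $f:=e+\|\dot\u\|_6+\|\nabla\theta\|_6$ is square integrable in time.

Let $X=e+\|\nabla\rho\|_6$. We have $\|\nabla^2\u\|_6\le C(f+X)$ and $\|\div\u\|_\infty+\|\omega\|_\infty\le Cf$. The logarithmic inequality of \cite{BKM} gives $\|\nabla\u\|_\infty\le Cf\log(fX)$. Differentiating \eqref{mass}, we get $X'\le Cf\log(fX)\,X$. Therefore $X$ is bounded, and $\rho$ is H\"older continuous in $(t,x)$.

Maximal $L^qL^r$ regularity for parabolic systems with continuous coefficients \cite{DHP} now gives, in turn:
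\begin{itemize}
\item $\theta\in L^6W^{2,3}$, hence $\nabla p\in L^6L^6$;
\item $\partial_t\u,\nabla^2\u\in L^6L^6$, hence $\nabla\u\in L^\infty L^\infty$;
\item $\nabla^2\theta\in L^6L^6$.
\end{itemize}
The maximum principle for \eqref{temp} then bounds $1/\theta$.

Finally, divide the parabolic equations by $\rho$ and perform the $H^k$ energy estimate. Use Moser's product inequalities, the commutator bound
\[
\|[\nabla^k,a]w\|_{3/2}\le C\big(\|\nabla a\|_6\|w\|_{H^{k-1}}+\|a\|_{H^k}\|w\|_6\big)
\]
with $a=1/\rho$, and $\|w\|_3^2\le C\|w\|_2\|w\|_{H^1}$. For $Y_k=1+\|(\rho,\u,\theta)\|_{H^k}^2$ this gives $Y_k'\le C(1+\|\nabla^2(\u,\theta)\|_6^2)Y_k$. Every $Y_k$ is thus bounded, a contradiction. \qed

\subsection{Proof of Proposition \ref{uniq}}

We drop the tildes and work on a finite time interval. The mass coordinate $\xi=\int_0^y\rho$ defines a bi-Lipschitz change of variables. With $v=1/\rho$, the system becomes
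\[
v_t=u_\xi,\qquad u_t=\sigma_\xi,\qquad E_t=q_\xi,
\]
where $\sigma,q\in L^2L^2$ are given by
\[
v\sigma=\nu u_\xi-R\theta,\qquad vq=\Big(\frac\kappa{c_v}E+\Big(\nu-\frac\kappa{c_v}\Big)\frac{u^2}2\Big)_\xi-R\theta u .
\]
For two solutions with the same data write $[f]=f_1-f_2$. Put $W=\int_0^t[\sigma]$ and $Z=\int_0^t[q]$. Then $W_\xi=[u]$ and $Z_\xi=[E]$, both $W_\xi$ and $Z$ vanish at the endpoints, and
\begin{gather*}
v_1W_t-\nu W_{\xi\xi}=-R[\theta]-\sigma_2[v],\qquad\nu[\log v]=W+R\int_0^t[\theta/v],\\
v_1Z_t-\frac\kappa{c_v}Z_{\xi\xi}=\Big(\nu-\frac\kappa{c_v}\Big)\Big[\frac{u^2}2\Big]_\xi-R[\theta u]-q_2[v].
\end{gather*}
Test the parabolic equations by $W$ and $Z$. We use $(v_1)_t=(u_1)_\xi$, the bound $|[\theta]|\le C(|W_\xi|+|Z_\xi|)$, and $H^1\subset L^\infty$. With $L^2$ norms and any $\gamma>0$,
\begin{align*}
\frac d{dt}\int v_1W^2+\nu\|W_\xi\|^2&\le\gamma\|Z_\xi\|^2+C_\gamma\|W\|^2+C\|\sigma_2\|^2\|[v]\|^2,\\
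\frac d{dt}\int v_1Z^2+\frac\kappa{c_v}\|Z_\xi\|^2&\le C\|W_\xi\|^2+C\|Z\|^2+C\|q_2\|^2\|[v]\|^2 .
\end{align*}
Add a small multiple of the second line to the first, and then choose $\gamma$ small. Together with the formula for $[\log v]$, this shows that
\[
Y=\|W\|^2+\|Z\|^2+\|[v]\|^2+\int_0^t\big(\|W_\xi\|^2+\|Z_\xi\|^2\big)
\]
satisfies $Y\le C\int_0^t(1+\|\sigma_2\|^2+\|q_2\|^2)Y$. Hence $Y=0$. \qed

\section{Uniform bounds}

In this section we prove global existence and \eqref{bounds}. Put $H(t)=\|E(t)\|_\infty^{1/2}$. We work on an interval $[0,T]\subset[0,T_{\max})$ on which
\begin{equation}\label{boot}
K^{-1}\le\rho\le K,\qquad\ep^2H\le\delta_1 .
\end{equation}
The constants $c_0,C_0$ depend only on $M$, $Q$ and $R,c_v,\mu,\eta,\kappa$. The constants $c,C,C_1$ may also depend on $K$. None of them depends on $\ep$, $N$, $T$ or $\delta$. We shall choose $K$ in terms of $c_0,C_0$, then $\delta_1$ in terms of $K$, and finally $\delta\le1$.

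\step0 \emph{Energy and entropy.} The means $\av\rho$ and $\av{\rho E}\le C_0$ are conserved. By \eqref{temp},
\[
\frac d{dt}\av{\rho(c_v\log\theta-R\log\rho)}=\av{\theta^{-1}\S:\nabla\u}+\kappa D,\qquad D(t):=\av{|\nabla\log\theta|^2}.
\]
The mean on the left is at least $-C_0$ initially, by \eqref{H1}. It is at most $C_0$ at all times, by the energy bound. Using also $\rho\log\rho\ge-1$ and Jensen's inequality, we obtain
\begin{equation}\label{basic}
\av{\rho\log\theta}\ge-C_0,\qquad c_0\le\av{\rho\theta}\le C_0,\qquad\int_0^T\big(D+\av{\theta^{-1}\S:\nabla\u}\big)dt\le C_0 .
\end{equation}
A ball of radius $r\le1$ meets at most $C_0(1+r/\ep)^2$ period cells. So every periodic $f\ge0$ satisfies
\begin{equation}\label{pack}
\fint_{B_r(x)}f\le C_0\big(\ep^2r^{-3}+r^{-1}\big)\av f,\qquad r\le1 .
\end{equation}

\step1 \emph{Velocity and temperature.} Let
\[
\beta(t)=1+t^{-1/4}+\ep t^{-3/4},\qquad B(t)=\min\{N,\beta(t)\}.
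\]
Both functions are nonincreasing and at most double when $t$ is halved. We show that, for a suitable $\delta_1=\delta_1(K)$,
\begin{equation}\label{HB}
H(t)\le CB(t)\qquad\text{on }(0,T].
\end{equation}

Consider a time $t_*>0$ such that $h:=H(t_*)>1$ and $H\le2h$ on $[t_*/2,t_*]$. Let $x_*$ be a maximum point of $E(t_*)$, and let $r=\min\{\sqrt{t_*}/2,\,1/(2h)\}$. Proposition \ref{hold}, with $2h$ in place of $h$, gives
\begin{equation}\label{ball}
E(t_*)\ge h^2/2\qquad\text{on }B_{cr}(x_*).
\end{equation}
Since $\av E\le C$, inequality \eqref{pack} yields $h^2\le C_1(\ep^2r^{-3}+r^{-1})$. Fix $\delta_1=1/(16C_1)$. If $r=1/(2h)$, then \eqref{boot} gives $h^2\le\frac12h^2+2C_1h$. Thus
\begin{equation}\label{alt}
h\le4C_1,\qquad\text{or}\qquad r=\sqrt{t_*}/2\ \text{ and }\ h\le C\beta(t_*).
\end{equation}

First let $t_*$ maximize $H/\beta$ on $(0,T]$. Then $H\le2H(t_*)$ on $[t_*/2,t_*]$. Either $H(t_*)\le1$ or \eqref{alt} applies, and in both cases $H\le C\beta$ on $(0,T]$.

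Next let $t_*$ maximize $H$ on $[0,T]$. We want $h\le CN$. By \eqref{alt} we may assume that $t_*>0$, $h>1$ and $r=\sqrt{t_*}/2$. Rescale by \eqref{scal} with this $r$, $t_0=0$ and $x_0=x_*$. The rescaled solution has $E\le1$ for $0\le t\le4$, so $p^2\le C\theta$. The weight $w=\exp(-\sqrt{1+|x|^2})$ satisfies $|\nabla w|+|\Delta w|\le Cw$. Testing \eqref{mom} by $w\u$ and \eqref{en} by $w$ on $\R^3$, we get
\begin{align*}
\frac d{dt}\int\tfrac12\rho|\u|^2w+\frac\mu2\int|\nabla\u|^2w&\le C\int\rho Ew,\\
\frac d{dt}\int\rho Ew&\le\frac\mu2\int|\nabla\u|^2w+C\int\rho Ew .
\end{align*}
Add these and apply Gronwall's lemma. The result is $\int\rho Ew\le C(rN)^2$ at $t=4$. By \eqref{ball} the same integral is at least $c(rh)^2$. Hence $h\le CN$, and \eqref{HB} is proved.

\step2 \emph{Oscillation on cross-sections.} Let $\tau(t)=\min\{\sqrt t,1\}$. Since
\[
\min\{N,\ep t^{-3/4}\}\le N^{1/3}(\ep t^{-3/4})^{2/3}\le t^{-1/2},
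\]
we have $\tau B\le3$. So Proposition \ref{hold} applies at time $t$ with $r=c\tau(t)$ and $h=CB(t)$. For the spatial $C^{1/2}$ seminorms it gives
\begin{equation}\label{semi}
B\,[\u(t)]_{1/2}+[\theta(t)]_{1/2}\le CB^2\tau^{-1/2}.
\end{equation}
All error terms below will be bounded by the function
\[
g(t)=\ep t^{-3/4}B(t)\quad(t\le\ep^2),\qquad g(t)=\ep^{1/2}\tau(t)^{-3/2}\quad(t>\ep^2).
\]
We have $B\le3\ep t^{-3/4}$ for $t\le\ep^2$, and $B\le3\tau^{-1/2}$ for $t>\ep^2$. Consequently
\begin{equation}\label{Bg}
B^2\le3g\quad(t\le\ep^2),\qquad B^2(\ep/\tau)^{1/2}\le9g\quad(t>\ep^2).
\end{equation}
Splitting the integral at $t=(\ep/N)^{4/3}$ gives $\int_0^{\ep^2}g\le C_0(\ep^2N)^{2/3}$. Since $\ep^2\le\ep^2N\le\delta$, it follows that
\begin{equation}\label{intg}
\int_s^tg\le C_0\,\delta^{1/4}(1+t-s),\qquad0\le s\le t .
\end{equation}
By \eqref{HB}, \eqref{semi} and \eqref{Bg},
\begin{equation}\label{osc}
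|\theta(t,x_h,y)-\theta(t,x_h',y)|\le Cg(t)\qquad\text{for all }x_h,x_h',y .
\end{equation}

\step3 \emph{The equation for the density.} Let $\psi=\Delta^{-1}\div(\rho\u)$ and $\mathcal R_{ij}=\Delta^{-1}\partial_i\partial_j$, where $\Delta^{-1}$ produces functions of zero mean. Applying $\Delta^{-1}\div$ to \eqref{mom} gives the effective flux identity \cite{Ho95,Li}
\begin{equation}\label{flux}
\partial_t\psi+\mathcal R_{ij}(\rho u^iu^j)+p-\av p=\nu\div\u .
\end{equation}
Define
\[
V=\frac{e^{-\psi/\nu}}\rho,\qquad\Pi(t)=\av{p+\rho(u^3)^2},\qquad\Gamma=[u^j,\mathcal R_{ij}](\rho u^i)-\av{\rho(u^3)^2}.
\]
Since $\u\cdot\nabla\psi=u^j\mathcal R_{ij}(\rho u^i)$, equations \eqref{mass} and \eqref{flux} combine into
\begin{equation}\label{ode}
\nu\dot V+(\Pi+\Gamma)V=R\theta e^{-\psi/\nu}.
\end{equation}
By \eqref{basic}, $c_0\le\Pi\le C_0$. We claim that, for small $\delta$,
\begin{equation}\label{claims}
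\|\psi(t)\|_\infty\le C_0,\qquad\|\Gamma(t)\|_\infty\le Cg(t).
\end{equation}
We use the following bounds for sums over the dual lattice of $\mathbb T_\ep$:
\begin{equation}\label{sums}
\sum_{\xi_h\ne0}e^{-s|\xi|^2}\le C_0\ep^2s^{-3/2}\quad(s>0),\qquad
\sum_\xi e^{-s|\xi|^2}\le C_0\ep^2s^{-3/2}\quad(s\le\ep^2).
\end{equation}
They hold because the sums factorize: the nonzero $\xi_h$ contribute at most $C_0\ep^2s^{-1}e^{-c_0s/\ep^2}$, and $\xi_3$ contributes at most $C_0(1+s^{-1/2})$.

\smallskip\noindent\emph{The bound for $\psi$.} The function $P\psi$ has zero mean and $\partial_yP\psi=P(\rho u^3)$. Hence $|P\psi|\le2\av{\rho|\u|}\le C_0$. Also
\[
(I-P)\psi=-\int_0^\infty e^{s\Delta}\div(I-P)(\rho\u)\,ds .
\]
The integrand is bounded by $C_0s^{-1/2}\|\rho\u\|_\infty$. By Parseval's identity and \eqref{sums}, it is also bounded by $C_0\ep s^{-5/4}\av{|\rho\u|^2}^{1/2}$. Integrating the smaller of the two bounds, we get
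\begin{equation}\label{psi}
\|(I-P)\psi\|_\infty\le C_0\big(\ep^2\|\rho\u\|_\infty\av{|\rho\u|^2}\big)^{1/3}\le C(\ep^2N)^{1/3}.
\end{equation}
This is at most $1$ for small $\delta$.

\smallskip\noindent\emph{The bound for $\Gamma$.} For $\ell>0$ we have
\begin{equation}\label{split}
\mathcal R_{ij}=-\int_0^{\ell^2}\partial_i\partial_je^{s\Delta}\,ds+\mathcal R_{ij}e^{\ell^2\Delta}.
\end{equation}
The commutator of $\u$ with convolution by a kernel $k$ on $\R^3$ has norm at most $[\u]_{1/2}\int|k(z)||z|^{1/2}dz$ on $L^\infty$. Thus the first term of \eqref{split} contributes at most $C_0\ell^{1/2}[\u]_{1/2}\|\rho\u\|_\infty$ to $\Gamma$.

If $t\le\ep^2$, take $\ell=\sqrt t$. By \eqref{semi} and \eqref{Bg}, this contribution is at most $CB^2\le Cg$. By \eqref{sums}, $\|\mathcal R_{ij}e^{t\Delta}f\|_\infty\le C_0\ep t^{-3/4}\av{|f|^2}^{1/2}$. So each of the two halves of the remaining commutator is at most $C\ep t^{-3/4}B=Cg$. Also $\av{\rho(u^3)^2}\le C_0\le C_0g$.

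If $t>\ep^2$, take $\ell=\ep$. Fix $\chi\in C_c^\infty(\R^2)$, equal to $1$ near the origin and supported in $|\xi_h|<\pi/\max\{a_1,a_2\}$. The function
\[
m_{ij}(\xi)=e^{-|\xi|^2}\Big((1-\chi(\xi_h))\frac{\xi_i\xi_j}{|\xi|^2}+\chi(\xi_h)\delta_{i3}\delta_{j3}\Big)
\]
belongs to the Schwartz class. On the dual lattice, $\chi(\ep\xi_h)$ is the indicator function of $\{\xi_h=0\}$. Hence, on periodic functions,
\[
\mathcal R_{ij}e^{\ep^2\Delta}f=k_{ij}*f-\delta_{i3}\delta_{j3}\av f,\qquad\widehat{k_{ij}}(\xi)=m_{ij}(\ep\xi),
\]
and $\int|k_{ij}(z)||z|^{1/2}dz\le C_0\ep^{1/2}$. Since $\av{\rho u^3}=0$, the term with the mean contributes exactly $\av{\rho(u^3)^2}$ to the commutator. This cancels the last term in the definition of $\Gamma$. Therefore
\begin{equation}\label{Gam}
\|\Gamma\|_\infty\le C_0\,\ep^{1/2}[\u]_{1/2}\|\rho\u\|_\infty\le Cg\qquad(t>\ep^2),
\end{equation}
and \eqref{claims} is proved.

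\step4 \emph{One-dimensional bounds for the temperature.} The functions $\Theta_1=(P\sqrt\theta)^2$ and $\Theta_2=\exp(P\log\theta)$ lie between the extreme values of $\theta$ on each cross-section. By \eqref{osc}, both differ from $\theta$ by at most $Cg$. By \eqref{basic}, at each time $\theta$ takes a value in $[c_0,C_0]$. So $\min\Theta_1\le C_0+Cg$ and $\max\Theta_2\ge c_0-Cg$. As $\Theta_1$ and $\Theta_2$ depend on $y$ alone,
\[
\operatorname{osc}\sqrt{\Theta_1}\le\av{|\partial_y\sqrt\theta|}\le(D\av\theta)^{1/2},\qquad\operatorname{osc}\log\Theta_2\le\sqrt D .
\]
Moreover $\av\theta\le C_0\|1/\rho\|_\infty$. We conclude that
\begin{equation}\label{thb}
c_0e^{-\sqrt D}-Cg\le\theta\le C_0\big(1+D\|1/\rho\|_\infty\big)+Cg .
\end{equation}
The constant $K$ enters here only through the terms $Cg$.

\step5 \emph{The density.} We now follow the one-dimensional argument of \cite{KS}. For small $\delta$, \eqref{intg} and \eqref{claims} give $\int_s^t\|\Gamma\|_\infty\le\frac12(1+t-s)\inf\Pi$. Integrating \eqref{ode} along particle paths and using $|\psi|\le C_0$, we find
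\begin{align}
\frac1{\rho(t,x)}&\le C_0+C_0\int_0^te^{-c_0(t-s)}\max\theta(s)\,ds,\label{up}\\
\frac1{\rho(t,x)}&\ge c_0e^{-C_0t}+c_0\int_0^te^{-C_0(t-s)}\min\theta(s)\,ds.\label{low}
\end{align}
Insert \eqref{thb} into \eqref{up}. The term $Cg$ contributes at most $C\delta^{1/4}\le1$, so
\[
\|1/\rho(t)\|_\infty\le C_0+C_0\int_0^tD\,\|1/\rho\|_\infty\,ds .
\]
By \eqref{basic} and Gronwall's lemma, $1/\rho\le C_0$.

For $t\le1$, \eqref{low} gives $1/\rho\ge c_0$ at once. For $t\ge1$ we use \eqref{thb}, \eqref{basic} and Jensen's inequality:
\[
\int_{t-1}^t\min\theta\,ds\ge c_0e^{-\sqrt{C_0}}-C\delta^{1/4}\ge\tfrac12c_0e^{-\sqrt{C_0}}
\]
for small $\delta$. Then \eqref{low} again bounds $1/\rho$ from below. We have shown that
\[
K_0^{-1}\le\rho\le K_0\qquad\text{on }[0,T],
\]
with a constant $K_0\ge M$ that does not depend on $K$, provided $\delta$ is small in terms of $K$.

\step6 \emph{Conclusion.} Take $K=2K_0$, and let $\delta_1$ be as in Step 1. Choose $\delta$ small enough for Steps 3 and 5. Decrease it further so that $\ep^2H(0)\le\delta_1/2$, and so that \eqref{HB} implies $\ep^2H\le C\ep^2N\le\delta_1/2$. Then \eqref{boot} holds strictly at $t=0$. Whenever it holds on $[0,T]$, it holds there with $K/2$ and $\delta_1/2$. By continuity it holds on $[0,T_{\max})$. Proposition \ref{cont} gives $T_{\max}=\infty$, and \eqref{bounds} follows.

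\section{Long-time behaviour and the limit $\ep\to0$}

From now on $K$ is fixed, and constants depend only on $M$, $Q$ and $R,c_v,\mu,\eta,\kappa$.

\subsection{Exponential decay}

Let $t\ge1$. Then $\u$ and $\theta$ are bounded in $C^{1/2}$, and $c\le\theta_*\le C$. With $\Phi(z)=z-1-\log z$, set
\[
\mathcal H=\big\langle\tfrac12\rho|\u|^2+c_v\theta_*\rho\,\Phi(\theta/\theta_*)+R\theta_*\rho\,\Phi(\rho_*/\rho)\big\rangle,\qquad
\mathcal D=\av{|\nabla\u|^2}+D .
\]
We have $\av{\S:\nabla\u}\ge\mu\av{|\nabla\u|^2}$. So Step 0 gives $\mathcal H'\le-c\mathcal D$ and $\mathcal H(1)\le\mathcal H(0)\le C$.

The Poincar\'e constant of $\mathbb T_\ep$ is bounded uniformly in $\ep$, and $\av{\rho\u}=0$. Hence $\av{|\u|^2}\le C\mathcal D$. Let $\theta_1=\exp\av{\log\theta}$. Then $c\le\theta_1\le C$ by \eqref{basic}, and
\[
\av{|\theta-\theta_1|^2}\le C\av{|\log(\theta/\theta_1)|^2}\le CD .
\]
Conservation of energy reads $c_v\av{\rho(\theta_*-\theta)}=\frac12\av{\rho|\u|^2}$, so $|\theta_*-\theta_1|^2\le C\mathcal D$. Since $\Phi(z)\le C\log^2z$ for bounded $z$, we obtain
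\[
\av{|\theta-\theta_*|^2}\le C\mathcal D,\qquad\mathcal H\le C\mathcal D+C\av{|\rho-\rho_*|^2}.
\]

The last term is controlled by the usual corrector $\mathcal J=\av{(\rho-\rho_*)\psi}$, which satisfies $|\mathcal J|\le C\mathcal H$. By \eqref{mass} and \eqref{flux},
\begin{align*}
\mathcal J'&=\av{\rho\u\cdot\nabla\psi}+\big\langle(\rho-\rho_*)\big(\nu\div\u-\mathcal R_{ij}(\rho u^iu^j)-p\big)\big\rangle\\
&\le-\tfrac12R\theta_*\av{|\rho-\rho_*|^2}+C\mathcal D .
\end{align*}
For a small $\gamma>0$, the functional $\mathcal H+\gamma\mathcal J$ is comparable to $\mathcal H$, and its derivative is at most $-c\mathcal H$. Thus $\mathcal H\le Ce^{-ct}$.

If $f$ is bounded in $C^{1/2}$, then $|f|\ge\frac12\|f\|_\infty$ on a ball of radius $c\|f\|_\infty^2$. By \eqref{pack}, $\|f\|_\infty^8\le C\av{f^2}$. This proves \eqref{decay} for $\u$ and $\theta$. By \eqref{psi}, the bound for $P\psi$ and \eqref{Gam}, each of $\psi$, $\Gamma$ and $\Pi-R\rho_*\theta_*$ is bounded by $C\|\u\|_\infty$. Equation \eqref{ode} therefore becomes
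\[
\nu\dot V+R\rho_*\theta_*(V-1/\rho_*)=O(e^{-ct}).
\]
This gives \eqref{decay} for $\rho$ and completes the proof of Theorem \ref{T1}. \qed

\subsection{The one-dimensional limit}

Under \eqref{H3} we have $N\le C$, and Theorem \ref{T1} applies for small $\ep$, with $3M^2$ in place of $M$. The functions $\rho_\ep,1/\rho_\ep,\u_\ep,\theta_\ep$ are uniformly bounded. By \eqref{basic},
\[
\int_0^\infty\av{|\nabla\u_\ep|^2+|\nabla\theta_\ep|^2}\,dt\le C .
\]
By Proposition \ref{hold}, $\u_\ep$ and $\theta_\ep$ are uniformly H\"older continuous in $(t,x)$ for $t\ge t_0>0$. Recall that $Pu^1_\ep=Pu^2_\ep=0$. So there are functions $\tilde u,\tilde\theta$ of $(t,y)$ such that, along a subsequence,
\begin{equation}\label{conv}
\|\u_\ep(t)-(0,0,\tilde u(t))\|_\infty+\|\theta_\ep(t)-\tilde\theta(t)\|_\infty\to0,
\end{equation}
boundedly, and locally uniformly in $t>0$. Moreover $\partial_yPu^3_\ep$ and $\partial_yP\theta_\ep$ converge weakly in $L^2$ to $\partial_y\tilde u$ and $\partial_y\tilde\theta$.

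Average the equations over cross-sections. Omitting the index $\ep$ and using $P\S_{33}=\nu\partial_yPu^3$, we get
\begin{align*}
\partial_tP\rho+\partial_yP(\rho u^3)&=0,\\
\partial_tP(\rho u^3)+\partial_yP\big(\rho(u^3)^2+R\rho\theta\big)&=\nu\,\partial_y^2Pu^3,\\
\partial_tP(\rho E)+\partial_yP\big(\rho(E+R\theta)u^3\big)&=\kappa\,\partial_y^2P\theta+\partial_yP(\S\u)^3 .
\end{align*}
The three conserved densities are bounded, and their time derivatives are bounded in $L^2(0,T;H^{-1})$. Along a further subsequence they converge weakly-$*$, uniformly on each $[0,T]$. Let $\tilde\rho$ be the limit of $P\rho_\ep$.

Every nonlinear term except the last is $\rho_\ep$ times a function that converges strongly by \eqref{conv}. The last one is
\[
P(\S\u_\ep)^3=\nu\tilde u\,\partial_yPu^3_\ep+P\big(\S(\u_\ep-(0,0,\tilde u))\big)^3,
\]
and its second part tends to zero in $L^1((0,T)\times(0,1))$. Thus $(\tilde\rho,\tilde u,\tilde\theta)$ is a bounded weak solution with the data \eqref{H4}. By Proposition \ref{uniq} the whole family converges.

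The equilibria $(\rho_*,\theta_*)$ converge by \eqref{H4}, and the limit solution inherits \eqref{decay}. So for $t\ge T\ge1$ the two solutions differ pointwise by at most $Ce^{-cT}+o(1)$. This proves (i) and (ii), and reduces (iii) to bounded time intervals.

\subsection{Density fluctuations}

Fix $T$. Let $\tilde\psi$ be the primitive of $\tilde\rho\tilde u$ with zero mean on $(0,1)$. Put $\tilde\Pi=\int_0^1(\tilde p+\tilde\rho\tilde u^2)dy$ and $\tilde V=e^{-\tilde\psi/\nu}/\tilde\rho$. By \eqref{mom1}, $\tilde\psi$ is in $H^1$ in space-time and
\[
\partial_t\tilde\psi+\tilde u\,\partial_y\tilde\psi=\nu\,\partial_y\tilde u-\tilde p+\tilde\Pi .
\]
In the mass coordinate of Section 5.3 it follows that $\tilde V$ satisfies \eqref{ode} with $\Gamma=0$.

Multiply \eqref{ode} by $2\rho V$ and take the mean. For $I_\ep=\av{\rho_\ep V_\ep^2}$ and $\tilde I=\av{\tilde\rho\tilde V^2}$ we obtain
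\begin{align*}
\nu I_\ep'+2\Pi_\ep I_\ep&=2R\av{\theta_\ep e^{-2\psi_\ep/\nu}}-2\av{\Gamma_\ep\rho_\ep V_\ep^2},\\
\nu\tilde I'+2\tilde\Pi\tilde I&=2R\av{\tilde\theta e^{-2\tilde\psi/\nu}} .
\end{align*}
By \eqref{psi} and the convergence of $P(\rho_\ep u^3_\ep)$, we have $\psi_\ep\to\tilde\psi$ uniformly on $[0,T]$. Also $\Pi_\ep\to\tilde\Pi$ in $L^1(0,T)$, and $\int_0^T\|\Gamma_\ep\|_\infty\le C\int_0^Tg\to0$. Hence, uniformly on $[0,T]$,
\begin{equation}\label{defect}
I_\ep(t)-\tilde I(t)=\exp\Big(-\frac2\nu\int_0^t\tilde\Pi\Big)\big(I_\ep(0)-\tilde I(0)\big)+o(1).
\end{equation}

On the other hand,
\[
\frac1{\rho_\ep}-\frac1{\tilde\rho}=\frac{(\rho_\ep-\tilde\rho)^2}{\rho_\ep\tilde\rho^2}-\frac{\rho_\ep-\tilde\rho}{\tilde\rho^2}.
\]
Multiply by $e^{-2\tilde\psi/\nu}$ and take the mean. The last term tends to zero by (ii). This convergence is uniform on $[0,T]$, because $\tilde\rho\in C([0,T];L^1)$ by \cite{DL}. Therefore
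\[
I_\ep(t)-\tilde I(t)=\Big\langle e^{-2\tilde\psi/\nu}\,\frac{(\rho_\ep-\tilde\rho)^2}{\rho_\ep\tilde\rho^2}\Big\rangle+o(1).
\]
The mean on the right lies between $c\,d_\ep(t)$ and $C\,d_\ep(t)$. Since $c\le\tilde\Pi\le C$, assertion (iii) follows from \eqref{defect}. Theorem \ref{T2} is proved. \qed

\begin{thebibliography}{99}
\bibitem{AZ} A. A. Amosov, A. A. Zlotnik, Generalized solutions ``in the large'' of the equations of the one-dimensional motion of a viscous heat-conducting gas, Dokl. Akad. Nauk SSSR 301 (1988), 11--15.
\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987), 803--847.
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984), 61--66.
\bibitem{BFJN} P. Bella, E. Feireisl, B. J. Jin, A. Novotn\'y, Robustness of strong solutions to the compressible Navier--Stokes system, Math. Ann. 362 (2015), 281--303.
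\bibitem{BFN} P. Bella, E. Feireisl, A. Novotn\'y, Dimension reduction for compressible viscous fluids, Acta Appl. Math. 134 (2014), 111--121.
\bibitem{BrKM} J. B\v rezina, O. Kreml, V. M\'acha, Dimension reduction for the full Navier--Stokes--Fourier system, J. Math. Fluid Mech. 19 (2017), 659--683; arXiv:1608.02343.
\bibitem{DHP} R. Denk, M. Hieber, J. Pr\"uss, Optimal $L^p$-$L^q$-estimates for parabolic boundary value problems with inhomogeneous data, Math. Z. 257 (2007), 193--224.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.
\bibitem{FWZ} E. Feireisl, H. Wen, C. Zhu, On Nash's conjecture for models of viscous, compressible, and heat conducting fluids, Math. Ann. 390 (2024).
\bibitem{Gi} M. Giaquinta, Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems, Princeton University Press, 1983.
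\bibitem{Ho95} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995), 215--254.
\bibitem{Ho97} D. Hoff, Discontinuous solutions of the Navier--Stokes equations for multidimensional flows of heat-conducting fluids, Arch. Ration. Mech. Anal. 139 (1997), 303--354.
\bibitem{HL13} X. Huang, J. Li, Serrin-type blowup criterion for viscous, compressible, and heat conducting Navier--Stokes and magnetohydrodynamic flows, Comm. Math. Phys. 324 (2013), 147--171.
\bibitem{HL18} X. Huang, J. Li, Global classical and weak solutions to the three-dimensional full compressible Navier--Stokes system with vacuum and large oscillations, Arch. Ration. Mech. Anal. 227 (2018), 995--1059.
\bibitem{IRS} D. Iftimie, G. Raugel, G. R. Sell, Navier--Stokes equations in thin 3D domains with Navier boundary conditions, Indiana Univ. Math. J. 56 (2007), 1083--1156.
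\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, Prikl. Mat. Mekh. 41 (1977), 282--291.
\bibitem{Li} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2, Oxford University Press, 1998.
\bibitem{MN} A. Matsumura, T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, J. Math. Kyoto Univ. 20 (1980), 67--104.
\bibitem{Na} J. Nash, Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un fluide g\'en\'eral, Bull. Soc. Math. France 90 (1962), 487--497.
\bibitem{RS} G. Raugel, G. R. Sell, Navier--Stokes equations on thin 3D domains. I, J. Amer. Math. Soc. 6 (1993), 503--568.
\bibitem{SWZ} Y. Sun, C. Wang, Z. Zhang, A Beale--Kato--Majda criterion for three dimensional compressible viscous heat-conductive flows, Arch. Ration. Mech. Anal. 201 (2011), 727--742.
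\bibitem{TZ} R. Temam, M. Ziane, Navier--Stokes equations in three-dimensional thin domains with various boundary conditions, Adv. Differential Equations 1 (1996), 499--546.
\bibitem{Vo} R. Vod\'ak, Asymptotic analysis of steady and nonsteady Navier--Stokes equations for barotropic compressible flow, Acta Appl. Math. 110 (2010), 991--1009.
\bibitem{ZA} A. A. Zlotnik, A. A. Amosov, On the stability of generalized solutions of equations of one-dimensional motion of a viscous heat-conducting gas, Siberian Math. J. 38 (1997), 663--684.
\end{thebibliography}

\end{document}
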